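\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\Ball}{\mathsf B}
\newcommand{\cBall}{\overline{\mathsf B}}
\newcommand{\sV}{\mathsf V}
\newcommand{\sR}{\mathsf R}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sfp}{\mathsf p}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\unif}{\delta_{\mathrm{unif}}}

\begin{document}
\title{Reconstruction for frustrated models on random graphs}
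\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a graphical model on a sparse random graph, can the value at one vertex be
estimated from the values far away? M\'ezard and Montanari conjectured that,
for frustrated models, the answer is the same as on the limiting tree.
We prove this at every density for all Poisson models with soft or hard-core
constraints that satisfy the convexity condition of the interpolation method.
No symmetry and no second moment hypothesis is needed. Whenever reconstruction
is impossible, we identify the local limit of the Gibbs measure and show that
the replica symmetric formula for the free energy is exact.

As applications, we determine the exponential growth rate of the number of
independent sets of an Erd\H os--R\'enyi graph of any constant average degree,
and the free energy of the diluted spin glass in an arbitrary external field,
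up to the zero-field critical temperature.
\end{abstract}

\section{Introduction and outline}

Let $G$ be a graph and $X$ a uniformly random independent set of $G$. Fix a
root vertex $r$, and suppose we learn which of the vertices far from $r$ belong
to $X$. The \emph{reconstruction problem} asks whether this helps us to guess
if $r$ belongs to $X$.

The same question can be put for any graphical model. Let $\cX$ be a finite
alphabet and $w$ a strictly positive probability vector on $\cX$, the external
field. Let $G$ have vertex set $[N]$, and let each edge $e$ be a $k$-tuple of
vertices carrying a weight $\psi_e:\cX^k\to[0,1]$. (We say `graph' and `tree'
also when $k>2$.) The configuration $X$ is drawn from the Gibbs measure
\begin{equation}\label{eq:gibbs}
\mu_G(x)=\frac{W_G(x)}{Z(G)},\qquad
W_G(x)=\prod_{v}w(x_v)\prod_e\psi_e(x_e).
\end{equation}
Two vertices are adjacent if they share an edge, and $\cBall(r,t)$ is the set of
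vertices at distance at least $t$ from $r$. Subscripts on measures denote
marginals, and $\|\cdot\|$ is the total variation norm. Put
\[
\rec_t(G,r)=\big\|\mu_{G,\{r\}\cup\cBall(r,t)}
-\mu_{G,r}\otimes\mu_{G,\cBall(r,t)}\big\|.
\]

\begin{definition}
Reconstruction is \emph{unsolvable} for a sequence of random models $\{G_N\}$
with uniformly random root $r$ if
$\lim_{t\to\infty}\limsup_{N\to\infty}\E\rec_t(G_N,r)=0$. Otherwise it is
\emph{solvable}.
\end{definition}

Since $\rec_t$ decreases in $t$, this is equivalent to the definition of
Gerschenfeld and Montanari \cite{GM}. They proved that the problem on a Poisson
random graph agrees with the problem on the limiting tree, provided that the
joint type of two independent samples from $\mu_{G_N}$ is close to uniform in a
suitable sense. They also showed that the two problems differ for the Ising
ferromagnet. Their hypothesis concerns the Gibbs measure on the random graph,
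and has to be verified by other means. It also forces almost all marginals to
be uniform, which excludes independent sets, $k$-SAT, and spin glasses in a field.

We replace it by a condition on the weights alone. The proof has three steps.
First, if reconstruction fails on the tree, then the marginals of the tree
measure are determined by the tree (Section~\ref{sec:endo}). Second, the tree
measure can then be planted in the random graph at a cost of only $o(N)$ in
relative entropy, which bounds the free energy from below
(Section~\ref{sec:lower}). These two steps do not use frustration. Third, for
frustrated models a matching upper bound survives local perturbations, and this
identifies the Gibbs measure (Section~\ref{sec:main}).

\subsection{Applications and related work}

\noindent{\bf The cavity method.} M\'ezard and Montanari \cite{MM} conjectured
that tree and graph reconstruction coincide for frustrated models. In the
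picture of Krzakala et al.\ \cite{PNAS}, the common threshold is the clustering
transition, and the replica symmetric solution is exact below it. We obtain
both the equivalence and the exactness from a hypothesis on the tree.

\smallskip\noindent{\bf Counting independent sets.} Methods based on Gibbs
uniqueness, such as \cite{DMS}, give the free energy of the hard-core model at
degree $d$ for fugacity $O(1/d)$. On Erd\H os--R\'enyi graphs the first moment
is too large by an exponential factor, because of fluctuations in the local
structure. Theorem~\ref{thm:hc} covers fugacity one for every $d$.

\smallskip\noindent{\bf Diluted spin glasses.} Guerra and Toninelli \cite{GT}
found the replica symmetric region in zero field. Montanari and Ren \cite{MR}
prove that Ising free energies are local under a spectral condition, for
bounded row sums of the couplings. The recent preprints \cite{OAI,Pan} establish
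the M\'ezard--Parisi formula, a variational principle over hierarchies of all
depths. We do not use it; our concern is with a region where no hierarchy is needed.

\subsection{Previous results}

For symmetric models, where the marginals on the tree are uniform, the theorem
of \cite{GM} was developed further in \cite{MRT}. Coja-Oghlan, Efthymiou,
Jaafari, Kang and Kapetanopoulos \cite{Chart} proved that the two thresholds
coincide for a broad class of symmetric models, including the Potts
antiferromagnet, and \cite{CKM} treats symmetric hard constraints. On regular
graphs the first moment is again a good guide: see \cite{BST} for the hard-core
model and \cite{GPY} for the Ising model at fixed magnetization. Closest to our
lower bound is work of Shriver \cite{Sh1,Sh2}. He shows that a homogeneous,
tail-trivial Gibbs measure on a regular tree is realized on random regular
graphs, with its annealed entropy.

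Without symmetry, the general results known to us assume correlation decay on
the graph itself. Bapst and Coja-Oghlan \cite{BC} derive the Bethe formula from
such assumptions on the random graph and on a planted version of it.
Coja-Oghlan, Perkins and Skubch \cite{CPS,CP} show that pairwise decorrelation
implies the belief propagation equations; our Proposition~\ref{prop:nec} is a
version of their results. For random $k$-SAT with $k$ large there are
model-specific results at positive temperature \cite{CMR}, and Wang, Yin, Yu and
Zhang \cite{WYYZ} recently found the zero-temperature reconstruction threshold
asymptotically as $k\to\infty$.

Several ingredients of our proofs are borrowed. Conditioning on the types of
local neighborhoods appears in \cite{BoC,DSS,BC}. Resampling balls in order to
exploit non-reconstruction appears in \cite{BST,Sh1}. Endogeny was introduced by
Aldous and Bandyopadhyay \cite{AB} and studied by spectral methods by Warren
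\cite{War}. The linear estimators are those of the Kesten--Stigum bound, cf.\
\cite{EKPS}. The interpolation is that of Franz--Leone and Panchenko--Talagrand
\cite{FL,PT}.

\subsection{Basic definitions}

A \emph{Poisson model} is given by $\cX$, $w$, an arity $k\ge2$, a density
$\gamma>0$, and a finitely supported law $\sfp$ on weights that is invariant
under permutations of the $k$ arguments. The graph $G_N$ has
$\mathrm{Poisson}(\gamma N)$ independent edges. Each is a uniform element of
$[N]^k$ with an independent weight of law $\sfp$. We write $d=k\gamma$ and
$F_N=N^{-1}\E\log Z(G_N)$, and $\pi_N$ is the empirical distribution of the $N$
single-site marginals of $\mu_{G_N}$. Throughout the paper we assume one of the
following.
\begin{itemize}
\item[(S)] \emph{Soft constraints:} all weights are strictly positive. Let
$\kappa$ be their smallest value, $\Delta$ the simplex of laws on $\cX$, and
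$\cF=[\kappa,1]^{\cX}$.
\item[(H)] \emph{Hard-core constraints:} there is a symbol $0$ such that
$\psi(x)=1$ whenever some $x_j=0$. Let $\kappa=w(0)$, let $\Delta$ be the set of
laws with $\eta(0)\ge\kappa$, and $\cF=\{b\in[\kappa,1]^{\cX}:b(0)=1\}$.
\end{itemize}

The local limit of $G_N$ is a tree $T$ with root $r$. Each vertex is the first
entry of $\mathrm{Poisson}(d)$ edges with independent weights, and the other
entries of these edges are its children. Let $T_t$ be the first $t$ generations
and $L_t$ the $t$-th generation. The \emph{belief propagation} recursion at a
vertex $v$, over its child edges $e=(v,u_2,\dots,u_k)$, is
\begin{equation}\label{eq:bp}
\eta_v(x)=\frac{w(x)}{Z_v}\prod_e m_e(x),\qquad
m_e(x)=\sum_{y_2,\dots,y_k}\psi_e(x,y_2,\dots,y_k)\prod_{j=2}^k\eta_{u_j}(y_j),
\end{equation}
where $Z_v$ is the normalization. If the inputs lie in $\Delta$, then
$m_e\in\cF$ and $\eta_v\in\Delta$. A law $\pi$ on $\Delta$ is a \emph{fixed
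point} if independent inputs of law $\pi$ give an output $\eta_r$ of law $\pi$.
Fixed points exist by Schauder's theorem. For any law $\pi$ on $\Delta$, the
\emph{Bethe free energy} is
\[
\cB(\pi)=\E\log Z_r-(k-1)\gamma\,\E\log Z_e,\qquad
Z_e=\sum_x\psi(x)\prod_{j=1}^k\eta_j(x_j),
\]
with independent inputs of law $\pi$ and $\psi\sim\sfp$.

A fixed point defines a random family $(\eta_v)_{v\in T}$ that satisfies
\eqref{eq:bp} everywhere. Given $T_t$, the subtrees at $L_t$ together with their
messages are independent copies of $(T,\eta)$, and $\eta_r\sim\pi$. Let $\mu$ be
the Markov chain on $T$ whose restriction to $T_t$ is \eqref{eq:gibbs}, with $w$
replaced by $\eta_v$ at each $v\in L_t$. Its root marginal is $\eta_r$.

\begin{definition}
A fixed point is \emph{extremal} if
$\E\|\mu_{\{r\}\cup L_t}-\mu_r\otimes\mu_{L_t}\|\to0$ as $t\to\infty$. It is
\emph{endogenous} if $\eta_r$ is almost surely a function of $T$.
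\end{definition}

Thus extremality means that reconstruction is unsolvable on the tree. We give
the word `frustrated' the following meaning, which is the usual positivity
condition of the interpolation method \cite{FL,PT,CP2}.

\begin{definition}
The model is \emph{frustrated} if, for every $l\ge1$, the following function of
a law $\rho$ on $\cX^l$ is convex:
\[
\Phi_l(\rho)=\E\sum_{x^1,\dots,x^k\in\cX^l}\ \prod_{a=1}^l
\big(1-\psi(x^1_a,\dots,x^k_a)\big)\prod_{j=1}^k\rho(x^j).
\]
\end{definition}

The condition involves neither $w$ nor $\gamma$. It holds in the examples below,
in each of which $\Phi_l$ is a nonnegative combination of even powers of linear
forms, or a power of a nonnegative linear form.
\begin{itemize}
\item Independent sets in graphs and hypergraphs: $\cX=\{0,1\}$ and
$\psi=1-x_1\cdots x_k$.
\item The Potts antiferromagnet: $k=2$ and $\psi=1-(1-\epsilon)\mathbf 1\{x_1=x_2\}$,
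with $0<\epsilon\le1$.
\item Spin glasses of even arity: $\cX=\{\pm1\}$ and
$\psi=(1+J\theta x_1\cdots x_k)/2$, with $0\le\theta<1$ and $J$ a fair sign.
Also the antiferromagnet $J=-1$.
\item $k$-SAT at positive temperature, for every $k$:
$\psi=1-(1-e^{-\beta})\mathbf 1\{x=J\}$, with $J$ uniform in $\{\pm1\}^k$.
\end{itemize}

Finally, $\Ball(r,t)$ consists of the vertices at distance at most $t$ from $r$
and the edges that contain a vertex at distance less than $t$. Random pairs
$(G,X)$ on $N$ vertices \emph{converge locally} to $(T,X)$ if, for each $t$, the
law of $\Ball(r,t)$ with its spins converges to the law of $T_t$ with spins drawn
from $\mu$.

\subsection{Main results}

\begin{thm}\label{thm:main}
For a frustrated Poisson model, at any density, reconstruction is unsolvable for
$\{G_N\}$ if and only if there is an extremal fixed point $\pi$. In that case
$\pi$ is the only extremal fixed point, $F_N\to\cB(\pi)$, $\pi_N\to\pi$ in
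probability, and $(G_N,X)$ converges locally to $(T,X)$.
\end{thm}

\noindent\emph{Remark 1:} Suppose that $w$ and all weights are invariant under a
transitive group of permutations of $\cX$, as in the examples of \cite{GM}. Then
$\pi_N$ is the point mass $\unif$ at the uniform law, and the chain of $\unif$ is
the free-boundary measure. So for such frustrated models we recover the
conclusion of the main theorem of \cite{GM} without its two-replica hypothesis.

\noindent\emph{Remark 2:} Frustration is used only through inequality
\eqref{eq:pos} for the given $\pi$. In symmetric models a first moment condition
can replace it; see the end of Section~\ref{sec:main}.

\medskip
Much of the picture holds without frustration.

\begin{thm}\label{thm:general}
The following hold for every Poisson model.
\begin{itemize}
\item[(a)] Every extremal fixed point is endogenous.
\item[(b)] Every extremal fixed point satisfies $\liminf_NF_N\ge\cB(\pi)$.
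\item[(c)] If reconstruction is unsolvable for $\{G_N\}$, then extremal fixed
points exist, and $F_N$ converges to the supremum of $\cB$ over them.
\end{itemize}
\end{thm}

In the next two cases we can check extremality directly.

\begin{thm}\label{thm:hc}
Let $d>0$ and $0<\lambda<1+\sqrt2$. Let $D$ be $\mathrm{Poisson}(d)$. There is
exactly one law on $[0,1]$ such that, for independent $p,p_1,p_2,\dots$ of this
law, $p/(1-p)$ is distributed as $\lambda\prod_{i\le D}(1-p_i)$. Reconstruction is
unsolvable for the hard-core model with fugacity $\lambda$ on the Poisson graph
of average degree $d$. On this graph, and on $G(N,d/N)$, in probability,
\[
\frac1N\log\sum_{I\ \mathrm{independent}}\lambda^{|I|}\ \longrightarrow\
\E\log\Big(1+\lambda\prod_{i\le D}(1-p_i)\Big)-\frac d2\,\E\log(1-p_1p_2).
\]
\end{thm}

\begin{thm}\label{thm:ising}
Consider the spin glass or the Ising antiferromagnet with $k=2$, in an arbitrary
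external field. If $d\theta^2<1$, then there is exactly one fixed point $\pi$,
reconstruction is unsolvable for $\{G_N\}$, and $F_N\to\cB(\pi)$.
\end{thm}

The constant in Theorem~\ref{thm:ising} is sharp for the spin glass in zero field
\cite{GM}. Two limitations should be kept in mind. The equivalence in
Theorem~\ref{thm:main} is false for general weights (Section~\ref{sec:ferro}).
Also, we do not treat hard constraints outside (H), such as $k$-SAT at zero
temperature.

\section{Random graph preliminaries}

Let $P$ be the law of $G_N$. A \emph{slot} is a pair $s=(e,j)$ with $j\in[k]$,
and $\partial s$ is the $j$-th vertex of $e$. We use the following standard facts.
\begin{itemize}
\item[(P1)] For fixed $t$, the empirical distribution of the balls $\Ball(v,t)$
converges in probability to the law of $T_t$, and their sizes have bounded
moments. In particular, a set of expected size $o(N)$ meets $\Ball(r,t)$ with
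probability $o(1)$.
\item[(P2)] Delete the edges of $\Ball(r,t)$ and its vertices at distance less
than $t$. Given the ball, what remains is a Poisson graph $G'$ on the remaining
vertex set $V'$, with unchanged intensity per tuple.
\item[(P3)] Seen from a random edge, $G_N$ converges to the tree formed by an
edge $e$ with $k$ independent copies of $T$ attached. For bounded $g$,
$\E\sum_{\partial s=r}g(s)=\gamma\,\E\sum_{s\in e}g(s)$. Let $\tau(s)$ be the tree
that hangs from $\partial s$ when the edge of $s$ is removed. By unimodularity
\cite{AL}, an almost sure property of $T$ almost surely holds for all $\tau(s)$.
\item[(P4)] All marginals of \eqref{eq:gibbs} lie in $\Delta$, also after fields
from $\cF$ are put on the vertices. Adding an edge multiplies $Z$ by a number in
$[\kappa,1]$. (Under (H), changing a spin to $0$ decreases no edge weight.)
\end{itemize}

\begin{lemma}\label{lem:conc}
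$N^{-1}\log Z(G_N)-F_N\to0$ in probability. If $Q$ is a law on graphs with
$\KL(Q\|P)=o(N)$, then $\E_Q\log Z=NF_N+o(N)$.
\end{lemma}
\begin{proof}
By (P4), adding or moving an edge changes $\log Z$ by at most $\log(1/\kappa)$.
Azuma's inequality given the number of edges, together with the Poisson
concentration of that number, gives
$\log\E\exp\{z(\log Z-NF_N)\}\le Cz^2N$ for $|z|\le1$. This proves the first
claim. The entropy inequality then yields
$z(\E_Q\log Z-NF_N)\le\KL(Q\|P)+Cz^2N$, which proves the second.
\end{proof}

For a law $\nu$ on $\cX^n$ let
$\mathsf D(\nu)=n^{-2}\sum_{i,j}\|\nu_{ij}-\nu_i\otimes\nu_j\|$.

\begin{lemma}\label{lem:pure}
If $\nu'\le K\nu$ are laws on $\cX^n$ and $i_1,\dots,i_l$ are independent and
uniform, then
\[
\E\|\nu'_{i_1\dots i_l}-\nu_{i_1}\otimes\dots\otimes\nu_{i_l}\|
\le l|\cX|^lK\sqrt{\mathsf D(\nu)}.
\]
\end{lemma}
\begin{proof}
Let $0\le g\le K$. For a suitable choice of signs, Cauchy--Schwarz gives
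\[
\frac1n\sum_i|\Cov_\nu(g,\mathbf 1\{X_i=x\})|
=\Cov_\nu\Big(g,\frac1n\sum_i\pm\mathbf 1\{X_i=x\}\Big)\le K\sqrt{\mathsf D(\nu)}.
\]
Apply this with $g=(d\nu'/d\nu)\prod_{a<j}\mathbf 1\{X_{i_a}=x_a\}$ for
$j=1,\dots,l$, and telescope.
\end{proof}

\begin{propo}\label{prop:nec}
Suppose reconstruction is unsolvable for $\{G_N\}$. Then every subsequential
limit in distribution of $\pi_N$ is almost surely an extremal fixed point, and
$\limsup F_N\le\limsup\E\cB(\pi_N)$.
\end{propo}
\begin{proof}
A random vertex lies in $\cBall(r,t)$ with high probability, so unsolvability
implies $\mathsf D(\mu_{G_N})\to0$ in probability. Fix $t\ge1$, take $G'$ and $V'$
as in (P2), and let $L$ be the sphere of radius $t$. The marginal of $\mu_{G_N}$
on $V'$ is proportional to $J(x_L)\mu_{G'}(x)$, where $J$ is the partition
function of the deleted part. If the ball has $n$ vertices and edges in total,
then $\kappa^n\le J\le1$. Hence $\mu_{G'}\le\kappa^{-n}\mu_{G_N,V'}$. By
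Lemma~\ref{lem:pure} with $l=1,2$, we get $\mathsf D(\mu_{G'})\to0$, and the
empirical distribution of the marginals of $\mu_{G'}$ is asymptotically $\pi_N$.

Given the ball, $G'$ is exchangeable. So we may regard $L$ as a uniformly random
tuple of distinct vertices, independent of $G'$. By Lemma~\ref{lem:pure} for
$\nu=\nu'=\mu_{G'}$, the law of $X_L$ under $\mu_{G'}$ is asymptotically a product
of independent samples from $\pi_N$. Now suppose $\pi_N$ converges in distribution
to a random $\pi$ along a subsequence. Jointly with this, the restriction of
$\mu_{G_N}$ to $\Ball(r,t)$ converges to the Gibbs measure on $T_t$ with boundary
weights drawn independently from $\pi$.

Given $G_N$, the root marginal has law $\pi_N$. The case $t=1$ therefore shows
that $\pi$ is almost surely a fixed point. The quantity $\rec_t$ is a continuous
function of the measure on the ball, so $\E\rec_t(G_N,r)$ converges to its
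analogue on the tree. The latter decreases in $t$ for each fixed point, and
letting $t\to\infty$ shows that $\pi$ is almost surely extremal.

For the last claim we use the scheme of \cite{ASS}. Take $t=1$. By the above,
$\E\log Z(G_N)-\E\log Z(G')=\E\log Z_r+o(1)$, with inputs drawn from $\pi_N$. We
obtain $G_{N-1}$ from $G'$ by adding a Poisson number of random edges, of mean
$\gamma(N-1)-\gamma N(1-1/N)^k\to(k-1)\gamma$. By Lemma~\ref{lem:pure} this adds
$(k-1)\gamma\,\E\log Z_e+o(1)$ to $\E\log Z(G')$. Uniform integrability follows
from (P4). Thus $NF_N-(N-1)F_{N-1}=\E\cB(\pi_N)+o(1)$, and we sum over $N$.
\end{proof}

\section{Proof of Theorem \ref{thm:general}(a)}\label{sec:endo}

Fix an extremal fixed point. We compare two variances at the root: one created by
the randomness of the messages given $T$, and one created by observing distant
spins. The first is strictly expanded by a certain linear recursion, and the
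second grows at least as fast, up to a vanishing error.

For $b\in\cF$, let $\mu^b$ be $\mu$ reweighted by $b(X_r)$. For
$g:\cX\to\mathbb R$ define
\begin{gather*}
f_{g,b}(\eta)=\frac{\sum_xg(x)b(x)\eta(x)}{\sum_xb(x)\eta(x)},\qquad
\sV(g,b)=\E\Var\big(f_{g,b}(\eta_r)\mid T\big),\\
\sR_m(g,b)=\E\Var_{\mu^b}\big(\mu^b[g(X_r)\mid X_{L_m}]\big).
\end{gather*}
We must show that $\sV\equiv0$.

Let $n\ge1$ and $v\in L_n$. Under $\mu^b$, let $b_v\in\cF$ be the message sent to
$v$ by its parent edge, and let $g_v(y)=\mu^b[g(X_r)\mid X_v=y]$. The pair
$(g_v,b_v)$ depends only on $T_n$ and $(\eta_u)_{u\in L_n\setminus\{v\}}$, and
\[
f_{g,b}(\eta_r)=f_{g_v,b_v}(\eta_v).
\]
Moreover, $\mu^b$ restricted to the subtree at $v$ is the chain of that subtree
reweighted by $b_v$. Write $\sV_v=\sV(g_v,b_v)$.

\begin{lemma}\label{lem:V}
There are constants $C_0,c>0$ and $n_0$ such that the following hold for all $g,b$.
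For every $n$, almost surely $\sV_v\le C_0^2\sV(g,b)$ for all $v\in L_n$, and
$\E\sum_{v\in L_n}\sV_v\ge\sV(g,b)$. For $n=n_0$,
\[
\E\sum_{v\in L_n}\sV_v\ge(1+c)\sV(g,b).
\]
\end{lemma}
\begin{proof}
Write $f=f_{g,b}$, $\sV=\sV(g,b)$, $\omega=(gb)\otimes b$ and
$\zeta\wedge\zeta'=\zeta\otimes\zeta'-\zeta'\otimes\zeta$. Then
\[
f(\zeta)-f(\zeta')=\frac{\langle\omega,\zeta\wedge\zeta'\rangle}
{(b\cdot\zeta)(b\cdot\zeta')},
\]
and the denominator lies in $[\kappa^2,1]$. Let $\eta,\eta'$ be conditionally
independent copies of $\eta_r$ given $T$. Let $U$ be the smallest linear space
that contains $\eta\wedge\eta'$ almost surely. The form
$\omega\mapsto\E\langle\omega,\eta\wedge\eta'\rangle^2$ is positive definite on
$U$, so the projection of $\omega$ on $U$ has norm at most a constant times
$\sqrt{\sV}$. Since $U$ is closed, for almost every $T$ it contains
$\zeta\wedge\zeta'$ for all $\zeta,\zeta'$ in the support of the conditional law
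of $\eta_r$. For such $\zeta,\zeta'$ we conclude that
\begin{equation}\label{eq:sup}
|f(\zeta)-f(\zeta')|\le C_0\sqrt{\sV}\,\|\zeta-\zeta'\|,
\end{equation}
where $C_0$ does not depend on $g,b$.

Given $T$, the messages $(\eta_v)_{v\in L_n}$ are independent. Resample $\eta_v$
from its conditional law, and let $\eta_r^v$ be the new root message. Each of
$\eta_r,\eta_r^v$ is obtained from a law for $X_v$ by applying the same $n$
child-to-parent transition kernels. Each kernel has rows bounded below by $\kappa$
times a common probability vector. This vector is the cavity marginal of the parent
under (S), and $\delta_0$ under (H). Hence $\|\eta_r-\eta_r^v\|\le(1-\kappa)^n$, and
\begin{equation}\label{eq:infl}
|f(\eta_r)-f(\eta_r^v)|\le C_0(1-\kappa)^n\sqrt{\sV}\quad\text{almost surely.}
\end{equation}
Now $2\sV_v$ is the mean square of this difference, given $T_n$ and the other
messages at $L_n$. This proves the first claim.

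For the others we may assume $\sV=1$. Let $\tilde f=f(\eta_r)-\E[f(\eta_r)\mid T]$,
so that $|\tilde f|\le C_0$, and let $S=\sum_{v\in L_n}\E[\tilde f\mid T,\eta_v]$.
Given $T$, take the Hoeffding decomposition of $\tilde f$ in the independent
variables $\eta_v$. Its first-order part is $S$, and a component of order $j$ is
counted $j$ times in $\sum_v\sV_v$. Therefore
\[
\E\sum_v\sV_v\ge1+\E(\tilde f-S)^2 .
\]
With probability at least $1/(2C_0^2)$ we have $\E[\tilde f^2\mid T]\ge1/2$. Fix
such a $T$. If $\E[S^2\mid T]\le1/4$, then $\E[(\tilde f-S)^2\mid T]\ge1/4$.
Otherwise, the terms of $S$ are independent, centered, and bounded by
$C_0(1-\kappa)^n$ by \eqref{eq:infl}. With $\xi$ standard normal, the Berry--Esseen
theorem gives
\[
\E[(\tilde f-S)^2\mid T]\ge\prob\{S>C_0+1\mid T\}
\ge\prob\{\xi>2C_0+2\}-2C_0(1-\kappa)^n .
\]
For large $n$ this is at least a positive constant independent of $g,b$.
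\end{proof}

\begin{lemma}\label{lem:R}
For $n\ge1$ and $m\ge0$ there are random weights $a_v\in[1/|L_n|,1]$, $v\in L_n$,
not depending on $g,b$, such that
\[
\sR_{n+m}(g,b)\ge\E\sum_{v\in L_n}a_v\sR_m(g_v,b_v).
\]
For fixed $n$, we have $\E\sum_{v\in L_n}(1-a_v)\to0$ as $m\to\infty$.
\end{lemma}
\begin{proof}
Let $Y_v$ be the spins $m$ generations below $v$. Let $\delta_v$ be the largest
total variation distance between the laws of $Y_v$ given two values of $X_v$. It
depends only on the subtree at $v$ and its messages. Since $\eta_v$ has full
support, extremality implies $\delta_v\to0$ in probability as $m\to\infty$. Put
$a_v=(1+\sum_{u\in L_n\setminus\{v\}}\delta_u)^{-1}$. The last claim follows by
dominated convergence.

Fix the tree and messages, and take means and $L^2$ norms under $\mu^b$. Let
$\varphi_v=\mu^b[g(X_r)\mid Y_v]-\mu^b[g(X_r)]$. The squared maximal correlation
of $X_v$ and $Y_v$ is the second eigenvalue of the kernel $X_v\to Y_v\to X_v$. It
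is at most the Dobrushin coefficient of that kernel, hence at most $\delta_v$. By
the Markov property, for $u\neq v$,
\[
\Cov(\varphi_u,\varphi_v)\le\sqrt{\delta_u\delta_v}\,\|\varphi_u\|_2\|\varphi_v\|_2 .
\]
So $S=\sum_va_v\varphi_v$ satisfies, by the arithmetic-geometric mean inequality,
\[
\Var S\le\sum_va_v^2\|\varphi_v\|_2^2\Big(1+\sum_{u\ne v}\delta_u\Big)
=\sum_va_v\|\varphi_v\|_2^2=\Cov(g(X_r),S).
\]
Since $S$ is a function of $X_{L_{n+m}}$,
\[
\Var\big(\mu^b[g(X_r)\mid X_{L_{n+m}}]\big)\ge2\Cov(g(X_r),S)-\Var S
\ge\sum_va_v\|\varphi_v\|_2^2 .
\]
Finally, $(a_v,g_v,b_v)$ is independent of the subtree at $v$ and its messages.
Averaging over these turns $\|\varphi_v\|_2^2$ into $\sR_m(g_v,b_v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(a)]
Suppose $\sV\not\equiv0$, and let $A_m$ be the largest constant with
$\sR_m\ge A_m\sV$ for all $g,b$. Evaluating at one pair with $\sV>0$ shows that
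the sequence $A_m$ is bounded.

Write $\operatorname{osc}g=\max g-\min g$. We have $A_0>0$, because
$\sV\le(\operatorname{osc}g)^2$ and
$\sR_0\ge\kappa^2(\operatorname{osc}g)^2\min_{x,y}\E[\eta_r(x)\eta_r(y)]$. Given
$n$, choose $K$ with $C_0^2\,\E[|L_n|;|L_n|>K]\le1/2$. Lemmas~\ref{lem:V} and
\ref{lem:R} give
\[
\sR_n\ge\frac{A_0}K\,\E\Big[\sum_{v\in L_n}\sV_v;\,|L_n|\le K\Big]
\ge\frac{A_0}{2K}\sV .
\]
So $A_n>0$ for all $n$. The same lemmas with $n=n_0$ give, for all large $m$,
\[
A_{m+n_0}\ge A_m\Big(1+c-C_0^2\,\E\sum_{v\in L_{n_0}}(1-a_v)\Big)\ge(1+c/2)A_m .
\]
This contradicts boundedness. Hence $\sV\equiv0$, and $b\equiv1$ gives endogeny.
\end{proof}

\section{Proof of Theorem \ref{thm:general}(b) and (c)}\label{sec:lower}

Fix an extremal fixed point $\pi$. By part (a), $\eta_r=h(T)$ for a measurable
function $h$. By martingale convergence, $h_\ell(T_\ell)=\E[\eta_r\mid T_\ell]$
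tends to $h(T)$ almost surely.

For each slot $s$ of $T$ put $\eta_s=h(\tau(s))$. Let $m_s\in\cF$ be the message
\eqref{eq:bp} that the edge of $s$ sends to $\partial s$, computed from the
$\eta_{s'}$ at its other slots. By (P3) these messages satisfy the belief
propagation equations in all directions. Hence $\mu$ does not depend on the
choice of root, and
\begin{equation}\label{eq:marg}
\mu_v=\frac{w\prod_{\partial s=v}m_s}{Z_v},\qquad
\mu_e=\frac{\psi_e\prod_{s\in e}\eta_s}{Z_e},\qquad
\mu_{\partial s}=\frac{\eta_sm_s}{Z_e}\quad(s\in e).
\end{equation}
In this section $Z_v$ includes all slots at $v$. The restriction of $\mu$ to a
connected subtree is its Gibbs measure, with a field $m_s$ for each incident edge
that was left out. On a finite subtree it also equals
\begin{equation}\label{eq:treeform}
\prod_v\mu_v(x_v)\prod_e\frac{\mu_e(x_e)}{\prod_{s\in e}\mu_{\partial s}(x_{\partial s})}.
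\end{equation}
With $H$ denoting entropy, define
\[
\sS=\E H(\mu_r)+\gamma\,\E\Big[H(\mu_e)-\sum_{s\in e}H(\mu_{\partial s})\Big],
\qquad \sU=\E\mu[\log w(X_r)]+\gamma\,\E\mu[\log\psi_e(X_e)].
\]
By \eqref{eq:marg}, the vertex terms of $\sS+\sU$ add up to
$\log Z_r-\sum_{\partial s=r}\mu[\log m_s]$. The edge terms add up to
$(1-k)\log Z_e+\sum_{s\in e}\mu[\log m_s]$. So (P3) gives
\begin{equation}\label{eq:SUB}
\sS+\sU=\cB(\pi).
\end{equation}

On a finite graph we use approximate messages. Define the depth-$\ell$ unfolding
$\tau_\ell(s)$ recursively. The tree $\tau_0(s)$ is a single vertex. The tree
$\tau_{\ell+1}(s)$ has a root with one edge for each slot $s'\ne s$ such that
$\partial s'=\partial s$. This edge copies the edge of $s'$, with the trees
$\tau_\ell(s'')$ attached at its other slots $s''$. Put
$\eta_s=h_\ell(\tau_\ell(s))$ and compute $m_s$, $Z_v$, $Z_e$ as above. Let
$\nu_v$ and $\nu_e$ be given by the first two formulas of \eqref{eq:marg}, and let
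$\nu_s$ be the marginal of $\nu_e$ at $s\in e$. On $T$, all these converge to their
exact counterparts as $\ell\to\infty$.

We first show that on \emph{any} graph, a configuration that looks locally like
$\mu$ has free energy at most $\cB(\pi)$.

\begin{propo}\label{prop:upper}
Let $(G,X)$ be any random pairs on $N$ vertices that converge locally to $(T,X)$,
with $N^{-1}\E\sum_v\deg(v)^2$ bounded. Then
\[
H(X\mid G)+\E\log W_G(X)\le N\cB(\pi)+o(N).
\]
\end{propo}
\begin{proof}
We may assume $W_G(X)>0$ almost surely. Let $\ell=\ell(N)\to\infty$ so slowly that
local convergence holds jointly with the messages. Fix $n,t\ge1$ and give the
edges independent uniform labels in $[n]$. Let $G^i$ be $G$ without the edges of
label at most $i$. Let $W_i$ be the weight in which each removed edge is replaced
by the fields $m_s$ at its slots. Thus
\[
W_{i-1}=W_i\prod_{e\text{ of label }i}K_e,\qquad
K_e=\frac{\psi_e}{\prod_{s\in e}m_s}\le\kappa^{-k}.
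\]
Call an edge \emph{isolated} if no other edge with the same label is within
distance $2t$ of it. For an isolated edge $e$ of label $i$, let $D_e$ be the set of
vertices at distance less than $t$ from the vertices of $e$ in $G^i$. Let $D$ be
the union of these sets over the isolated edges of label $i$.

Set $X^0=X$. Obtain $X^i$ from $X^{i-1}$ by resampling the spins in $D$ from the
conditional law given by $W_i$. This law is a product over the sets $D_e$. Write
$\langle K_e\rangle$ for the mean of $K_e$ under it. Put
$\Psi_i=H(X^i)+\E\log W_i(X^i)$, with entropies conditional on $G$ and the labels.
The Gibbs variational principle on $D$ gives
\[
\Psi_{i-1}\le H(X^{i-1}_{D^c})+\E\log\sum_{x_D}W_{i-1}(x_D,X^{i-1}_{D^c}).
\]
With $W_i$ in place of $W_{i-1}$, the right side equals $\Psi_i$. We take the ratio
of the two sums, add over $i$, and use $\Psi_n\le\E\sum_v\log Z_v$. This gives
\begin{equation}\label{eq:ais}
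\Psi_0\le\E\sum_v\log Z_v+\E\sum_{e\text{ isolated}}\log\langle K_e\rangle
+k\log(1/\kappa)\,\E\#\{e\text{ not isolated}\}.
\end{equation}
Since $Z_e^{1-k}\ge1$, we have
$\log\langle K_e\rangle\le(1-k)\log Z_e+|\langle K_e\rangle-Z_e^{1-k}|$, and the
first term is nonnegative. Hence $\limsup\Psi_0/N$ is at most $\cB(\pi)$ plus two
errors. One counts the edges that are not isolated, and tends to $0$ as
$n\to\infty$ for fixed $t$. The other is the limit of
$N^{-1}\E\sum_{e\text{ isolated}}|\langle K_e\rangle-Z_e^{1-k}|$. The resampling
rule has bounded range and is continuous in the messages, so we may evaluate this
limit on the tree.

On the tree, $X^i$ restricted to any one component of $T^i$ has the law of $\mu$
restricted to that component. This follows by induction: the component lies inside
a component of $T^{i-1}$, and resampling preserves the restriction of $\mu$, which
is a Gibbs measure for $W_i$.

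Now let $e$ be isolated, with label $i$. Its vertices $v_1,\dots,v_k$ lie in
different components of $T^i$, so $\langle K_e\rangle=\sum_xK_e(x)\prod_j\rho_j(x_j)$.
Here $\rho_j$ is the conditional law of $X_{v_j}$ under $\mu$, given the spins at
distance $t$ in its own component. By the previous paragraph, these spins have
their law under $\mu$. They form part of the sphere of radius $t$ in the whole
tree, so by convexity $\E\|\rho_j-\mu_{v_j}\|$ is at most the reconstruction
quantity of $\mu$ at $v_j$ and depth $t$. By \eqref{eq:marg},
$\sum_xK_e(x)\prod_j\mu_{v_j}(x_j)=Z_e^{1-k}$. By (P3), the second error is therefore
at most
\[
C\,\E\big[\deg(r)\,\|\mu_{\{r\}\cup L_t}-\mu_r\otimes\mu_{L_t}\|\big],
\]
with $C$ independent of $n$ and $t$. Let $n\to\infty$, then $t\to\infty$, and use
extremality.
\end{proof}

Next we construct a planted model. Its entropy exceeds $N\sS$ by the relative
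entropy of its graph with respect to $G_N$.

\begin{propo}\label{prop:plant}
There are random pairs $(G,X)$ on $N$ vertices that converge locally to $(T,X)$,
such that $W_G(X)>0$, the degree sequence of $G$ has the same law as that of $G_N$,
and the law $Q$ of $G$ satisfies
\[
H(X\mid G)\ge N\sS+\KL(Q\|P)-o(N).
\]
\end{propo}
\begin{proof}
\emph{Rewiring.} Fix $\ell$ and draw $G_0$ from $P$. Give the slot $s=(e,j)$ the
\emph{color}
\[
c(s)=\big(j,\psi_e,\tau_\ell(e,1),\dots,\tau_\ell(e,k)\big).
\]
We identify a color with its set of slots. Let $\Gamma$ be the group of
color-preserving permutations of the slots. For $\sigma\in\Gamma$, let $G_0^\sigma$
be the graph in which $s$ is attached to $\partial(\sigma s)$.

Each slot has the same color in $G_0^\sigma$ as in $G_0$. Indeed, suppose that
$\tau_i$ is unchanged for some $i<\ell$. The branches of the new $\tau_{i+1}(s)$
come from the slots $s'\ne s$ with $\partial(\sigma s')=\partial(\sigma s)$, and
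each is determined by $c(s')=c(\sigma s')$. So the new $\tau_{i+1}(s)$ is the old
$\tau_{i+1}(\sigma s)$, which equals the old $\tau_{i+1}(s)$. It follows that
$\nu_v,\nu_e,\nu_s$ are unchanged too. It also follows that the rewirings partition
the set of graphs into orbits, on each of which $P$ is constant. Hence
$G_0^\sigma$ has law $P$ when $\sigma$ has the uniform law $U$ on $\Gamma$.

\smallskip\emph{Planting.} Given $G_0$, draw all $X_v\sim\nu_v$ and $Y_e\sim\nu_e$
independently, and let $Y_s$ be the entry of $Y_e$ at $s\in e$. Choose $\sigma$
uniformly among the elements of $\Gamma$ that maximize the number of slots with
$Y_s=X_{\partial(\sigma s)}$. Put $G=G_0^\sigma$. For a color $c$ and $y\in\cX$ let
\[
n_c(y)=\#\{s\in c:Y_s=y\},\qquad n'_c(y)=\#\{s\in c:X_{\partial s}=y\}.
\]
For each $(c,y)$, the agreeing pairs $(s,\sigma s)$ form a uniformly random maximum
matching between these two sets, independently for different $(c,y)$. The number
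of disagreeing slots is $\frac12\sum_{c,y}|n_c(y)-n'_c(y)|$.

Let $\nu_c$ be the common value of $\nu_s$ on $c$, and $\bar\nu_c$ the average of
$\nu_{\partial s}$ over $s\in c$. Call an error \emph{small} if its $\limsup$ in $N$
tends to $0$ as $\ell\to\infty$. On the tree, $\nu_s$ and $\nu_{\partial s}$ have the
same limit, so $N^{-1}\E\sum_c|c|\,\|\nu_c-\bar\nu_c\|$ is small.

For fixed $\ell$ there are countably many colors. By (P1), each $|c|/N$ tends to a
positive constant, and these constants add up to $d$. By Chebyshev's inequality,
\begin{equation}\label{eq:counts}
n_c(y)=|c|\nu_c(y)+o(N),\qquad n'_c(y)=|c|\bar\nu_c(y)+o(N)
\end{equation}
in probability. So the expected fraction of disagreeing slots is small.

\smallskip\emph{Local law.} Fix $t$, and condition on $G_0$ and $r$. Let $\xi$ be a
specification of $\sigma$ on the slots of a tree that makes this tree the ball
$\Ball(r,t)$ of $G$. Different $\xi$ give disjoint events. For uniform $\sigma$, the
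probability of $\xi$ is $U(\xi)=(1+o(1))\prod_{s\in\xi}|c(s)|^{-1}$.

Let $y$ be a configuration on this tree, and write $y_s$ for its value at the
vertex of $s$. Suppose that $X$ and $Y$ both agree with $y$ there. Then $\xi$ occurs
with conditional probability at least
$\prod_{s\in\xi}\max\{n_{c(s)}(y_s),n'_{c(s)}(y_s)\}^{-1}$. Fixing boundedly many
spins does not affect \eqref{eq:counts}. Hence the probability that $\xi$ occurs
and $X=y$ on the ball is at least
\[
(1-o(1))\,U(\xi)\prod_v\nu_v(y_v)\prod_e
\frac{\nu_e(y_e)}{\prod_{s\in e}\max\{\nu_s(y_s),\bar\nu_{c(s)}(y_s)\}}.
\]
This holds for $G_0$ outside a set of probability $o(1)$, uniformly over $\xi$ of
bounded size with colors in a fixed finite set.

Sum over $\xi$ and average over $G_0$. The factor $U(\xi)$ produces the ball of a
graph with law $P$. By (P1), the remaining product differs from
\eqref{eq:treeform} by an error that is small in probability. So every ball with
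spins has at least its probability under $(T,X)$, up to a small error. Both laws
have total mass one, so their total variation distance is small.

\smallskip\emph{Entropy.} All entropies in this paragraph are conditional on $G_0$.
The permutations of slots that preserve both the color and $Y$ act freely on the
set of maximizers $\sigma$. So there are at least $\prod_{c,y}n_c(y)!$ maximizers.
The bound on multinomial coefficients by entropy, and concavity, give
\[
H(\sigma\mid X,Y)\ge\E\log|\Gamma|-\E\sum_c|c|H(\nu_c).
\]
Let $K=\E\log|\Gamma|-H(\sigma)$. By the chain rule,
\[
H(X,Y\mid\sigma)\ge K+\E\sum_vH(\nu_v)+\E\sum_e\Big[H(\nu_e)-\sum_{s\in e}H(\nu_s)\Big].
\]
The two sums add up to $N$ times $\sS$ plus a small error. Next, $K$ is the relative
entropy of $(G_0,\sigma)$ with respect to the law in which $\sigma$ is uniform, so
$K\ge\KL(Q\|P)$ by data processing. Finally $H(Y\mid X,\sigma)/N$ is small, since
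$(X,\sigma)$ predicts all but a small fraction of the $Y_s$.

Now let $\ell=\ell(N)\to\infty$ so slowly that all the small errors tend to $0$. Then
$(G,X)$ converges locally to $(T,X)$, and
\[
H(X\mid G)\ge H(X\mid G_0,\sigma)\ge N\sS+\KL(Q\|P)-o(N).
\]
Under (S) we are done. Under (H), an edge with $\psi_e(X_e)=0$ must contain a
disagreeing slot. Change all spins on such edges to $0$. This makes $W_G(X)>0$ and
alters $o(N)$ spins in expectation. It therefore preserves the local limit and
changes the entropy by $o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(b) and (c)]
Take $(G,X)$ from Proposition~\ref{prop:plant}. The logarithms of the weights are
bounded on their supports, so local convergence gives $\E\log W_G(X)=N\sU+o(N)$. By
\eqref{eq:SUB},
\[
H(X\mid G)+\E\log W_G(X)\ge N\cB(\pi)+\KL(Q\|P)-o(N).
\]
Proposition~\ref{prop:upper} now forces $\KL(Q\|P)=o(N)$. The left side is also at
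most $\E_Q\log Z$, which is $NF_N+o(N)$ by Lemma~\ref{lem:conc}. This proves (b).
Part (c) follows from (b), Proposition~\ref{prop:nec}, and the continuity of $\cB$
on the compact set of laws on $\Delta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Assume that the model is frustrated and that $\pi$ is an extremal fixed point. Let
$m$ and $Z_e$ be computed from independent inputs of law $\pi$. The first lemma is
the standard inequality behind interpolation \cite{FL,PT}.

\begin{lemma}\label{lem:pos}
Let $\langle\cdot\rangle$ be any probability measure on $\cX^N$. For independent
uniform vertices $i_1,\dots,i_k$ and $\psi\sim\sfp$,
\begin{equation}\label{eq:pos}
\E\log\langle\psi(X_{i_1},\dots,X_{i_k})\rangle-k\,\E\log\langle m(X_{i_1})\rangle
+(k-1)\,\E\log Z_e\le0 .
\end{equation}
\end{lemma}
\begin{proof}
Expand each logarithm as $\log a=-\sum_{l\ge1}(1-a)^l/l$. Let $\rho$ be the joint
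empirical distribution of $l$ independent samples from $\langle\cdot\rangle$, and
let $\bar\rho=\int\eta^{\otimes l}\,d\pi(\eta)$. Regard $\Phi_l$ as a symmetric
$k$-linear form. The $l$-th term of the left side is
\[
-\frac1l\big\langle\Phi_l(\rho)-k\Phi_l(\rho,\bar\rho,\dots,\bar\rho)
+(k-1)\Phi_l(\bar\rho)\big\rangle .
\]
It is nonpositive, because $\Phi_l$ lies above its tangent at $\bar\rho$.
\end{proof}

Interpolation does not allow arbitrary local perturbations, since these depend on
the edges being interpolated. We therefore perturb only along a sparse random
subgraph, and interpolate the other edges. Color each edge green with probability
$\alpha$ and black otherwise, independently, where $0<\alpha<1/((k-1)d)$. The green
components of $T$ are then finite.

\begin{lemma}\label{lem:green}
We have $F_N\to\cB(\pi)$. Moreover, the green component of the root in $(G_N,X)$,
with its spins, converges in distribution to that in $(T,X)$.
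\end{lemma}
\begin{proof}
Fix a finite rooted tree $A$ with spins, and let $|A|$ be its number of vertices.
Let $f_v(x)$ indicate that the green component of $v$ with spins $x$ is isomorphic
to $A$. Let $\bar f$ be the probability of this event for the root of $(T,X)$. Let
$F_N(z)$ be the free energy after $W_G$ is multiplied by $\exp(z\sum_vf_v)$.

For $u\in[0,1]$, keep the green edges and the perturbation. Use
$\mathrm{Poisson}(u(1-\alpha)\gamma N)$ black edges, and put on each vertex
$\mathrm{Poisson}((1-u)(1-\alpha)d)$ independent fields distributed as $m$. Call the
resulting free energy $\phi_z(u)$, so that $\phi_z(1)=F_N(z)$. Differentiating the
Poisson laws shows that $\phi_z'(u)$ is $(1-\alpha)\gamma$ times the mean of the
first two terms of \eqref{eq:pos}. (The logarithms are bounded, as in (P4), since
changing one spin changes $\sum_vf_v$ by at most $|A|$.) Therefore
\[
F_N(z)\le\phi_z(0)-(k-1)(1-\alpha)\gamma\,\E\log Z_e .
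\]

At $u=0$ the model is a product over the green components, and all but $o(N)$
vertices lie in tree components. The component of $r$ with its fields converges to
the green component of $T$ with the messages of its incident black edges. The Gibbs
measure of the latter is the restriction of $\mu$. On a finite tree, the logarithm
of the partition function is exactly $\sum_v\log Z_v-(k-1)\sum_e\log Z_e$. Hence
\[
\phi_0(0)\to\E\log Z_r-(k-1)\alpha\gamma\,\E\log Z_e .
\]
Hoeffding's lemma on each component gives
$\phi_z(0)\le\phi_0(0)+z\bar f+z^2|A|^2/8+o(1)$. Altogether,
\[
\limsup_NF_N(z)\le\cB(\pi)+z\bar f+z^2|A|^2/8 .
\]
The case $z=0$ and Theorem~\ref{thm:general}(b) give $F_N\to\cB(\pi)$. By Jensen's
inequality, $F_N(z)\ge F_N+z\,\E f_r(X)$ with $X\sim\mu_{G_N}$. Letting $z\to0$ from
both sides, we get $\E f_r(X)\to\bar f$.
\end{proof}

\begin{lemma}\label{lem:local}
$(G_N,X)$ converges locally to $(T,X)$.
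\end{lemma}
\begin{proof}
Take any subsequential local limit; it is the tree $T$ with some random spins. Fix
$t$ and a rooted tree $A$ with spins, of depth at most $t$ and with $a$ edges. In
the limit, the green component of the root truncated at depth $t$ is isomorphic to
$A$ with probability
\[
\alpha^a\sum_{j\ge0}c_j(1-\alpha)^j .
\]
Here $c_j$ is the expected number of rooted copies of $A$ in $T_t$ whose vertices
of depth less than $t$ meet exactly $j$ further edges. We have $\sum_jc_j<\infty$,
so the series is analytic for $|1-\alpha|<1$. By Lemma~\ref{lem:green}, for all
small $\alpha>0$ it agrees with the corresponding series for spins drawn from $\mu$.
So the coefficients agree. But $c_0$ is the probability that $T_t$ with its spins is
isomorphic to $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If reconstruction is unsolvable, an extremal fixed point exists by
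Proposition~\ref{prop:nec}. Conversely, let $\pi$ be extremal.
Lemmas~\ref{lem:green} and \ref{lem:local} give the free energy and the local limit.

Let $q_t$ be the conditional law of $X_r$ given the spins at distance at least $t$.
When $\Ball(r,t)$ is a tree, $q_t$ is the same function of the ball and its boundary
spins on $G_N$ as on $T$. By Lemma~\ref{lem:local},
\[
\lim_N\E\|q_t-h_t(\Ball(r,t))\|=\E\|q_t-h_t(T_t)\|=:\varepsilon_t,
\]
where balls that are not trees are ignored. On $T$, extremality gives
$\E\|q_t-\eta_r\|\to0$, and endogeny gives $\E\|\eta_r-h_t(T_t)\|\to0$. Hence
$\varepsilon_t\to0$. Since $\mu_{G_N,r}$ is the mean of $q_t$ given $G_N$ and $r$,
\[
\E\|\mu_{G_N,r}-h_t(\Ball(r,t))\|\le\varepsilon_t+o(1),\qquad
\E\rec_t(G_N,r)=\E\|q_t-\mu_{G_N,r}\|\le2\varepsilon_t+o(1).
\]
The second bound shows that reconstruction is unsolvable. The first, with (P1),
shows that $\pi_N\to\pi$ in probability. As this holds for every extremal fixed
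point, there is only one.
\end{proof}

To justify Remark 2, suppose that $w$ is uniform, and that the average of each
weight $\psi$ over all but one argument is a constant $\xi_\psi$. Then $\unif$ is a
fixed point, and the left side of \eqref{eq:pos} is
$\E\log\langle\psi/\xi_\psi\rangle$. Suppose also that $\E[\psi/\xi_\psi]$ has
integral at most one against every product law $\rho^{\otimes k}$. Then
\eqref{eq:pos} follows from Jensen's inequality. For these models, extremality of
$\unif$ implies all the conclusions of Theorem~\ref{thm:main}, with no convexity
assumption.

\section{Two applications}

In both cases we show that \emph{every} fixed point is extremal. Existence of a fixed
point and Theorem~\ref{thm:main} then give the result.

\subsection{Independent sets}

The argument below conditions on the root being occupied, as is customary for this
model; compare Martin \cite{Mar}, who treats regular trees.

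\begin{proof}[Proof of Theorem \ref{thm:hc}]
Take $k=2$ and $w=(1,\lambda)/(1+\lambda)$. Fix any tree with messages that satisfy
\eqref{eq:bp}, and write $p_v=\eta_v(1)\le\lambda/(1+\lambda)$. In the chain on the
subtree at $v$, let $\tilde p_v$ be the conditional probability that $X_v=1$ given
the spins $t$ generations below. Put
$\chi_v(t)=\Var(\tilde p_v)/(p_v(1-p_v))\in[0,1]$. By Bayes' rule,
\[
\E[\tilde p_v\mid X_v=1]=p_v+\chi_v(t)(1-p_v),\qquad
\E[1-\tilde p_v\mid X_v=0]=1-(1-\chi_v(t))p_v .
\]
Suppose that $\chi_u(t)\le\chi$ for all children $u$ of $v$. Put $a=1-\chi$ and
\[
R=\lambda\prod_u(1-p_u)=\frac{p_v}{1-p_v},\qquad R'=\lambda\prod_u(1-ap_u)\le\lambda .
\]
The posterior odds at $v$ are $\lambda\prod_u(1-\tilde p_u)$. Given $X_v=1$, all
children are $0$ and their subtrees are independent, so these odds have conditional
mean at most $R'$. By concavity, $\E[\tilde p_v\mid X_v=1]\le R'/(1+R')$, which
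rearranges to
\[
\chi_v(t+1)\le\frac{R'-R}{1+R'} .
\]

Let $g(b)=\lambda b\prod_u(1-bp_u)$, so that $aR'-R=g(a)-g(1)$. For $b\in[0,1]$, the
quantity $-g'(b)$ is affine in each of the variables $bp_u\in[0,\lambda/(1+\lambda)]$.
It is therefore largest at a corner of this cube. At a corner with $j$ nonzero
coordinates it equals $\lambda(j\lambda-1)/(1+\lambda)^j$. This is less than one for
$j\le2$ because $\lambda<1+\sqrt2$, and for $j\ge3$ because
$(1+\lambda)^j>j\lambda^2$. It tends to $0$ as $j\to\infty$. So $-g'\le c$ for some
$c=c(\lambda)\in[0,1)$, and $aR'-R\le c\chi$. Consequently
\[
\chi_v(t+1)\le\chi\,\frac{R'+c}{1+R'}\le\chi\,\frac{\lambda+c}{1+\lambda}.
\]
By induction $\chi_r(t)\le((\lambda+c)/(1+\lambda))^t\to0$, which proves extremality.

The stated limit is $\cB(\pi)+\log(1+\lambda)$, and convergence in probability follows
from Lemma~\ref{lem:conc}. Finally, $G_N$ and $G(N,d/N)$ can be coupled to differ in
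$O(1)$ edges in expectation, so by (P4) they have the same limit.
\end{proof}

\subsection{Ising models in a field}

\begin{proof}[Proof of Theorem \ref{thm:ising}]
We follow the information percolation argument of Evans and Schulman \cite{ES}. Fix
the tree and the messages. Two spins with joint law proportional to
$(1+ax)(1+by)(1\pm\theta xy)$ have squared correlation
\[
\theta^2\,\frac{(1-a^2)(1-b^2)}{(1-\theta^2a^2)(1-\theta^2b^2)}\le\theta^2 .
\]
Let $u$ be a child of $v$, and consider the channel from $X_u$ to $X_v$. If $X_u=1$
with probability $s$, let $o(s)$ be the probability that $X_v=1$. The correlation
bound, valid for every input law, says that
$o'(s)^2/(o(s)(1-o(s)))\le\theta^2/(s(1-s))$. Equivalently, $\theta^2H(s)-H(o(s))$ is
concave, where $H$ is the binary entropy.

Let $Y_u$ be the spins of $L_t$ below $u$. Since $Y_u,X_u,X_v$ is a Markov chain,
this concavity gives $I(X_v;Y_u)\le\theta^2I(X_u;Y_u)$ for the mutual information
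under $\mu$. The $Y_u$ are conditionally independent given $X_v$, so
$I(X_v;Y_v)\le\theta^2\sum_uI(X_u;Y_u)$. Iterating,
\[
\E\,I(X_r;X_{L_t})\le\theta^{2t}\,\E|L_t|\log2=(d\theta^2)^t\log2\to0 .
\]
Pinsker's inequality gives extremality.
\end{proof}

\section{The ferromagnet, and what remains open}\label{sec:ferro}

Gerschenfeld and Montanari showed that tree and graph reconstruction differ for the
Ising ferromagnet on random regular graphs. The same example shows that the
frustration hypothesis cannot simply be removed from Theorem~\ref{thm:main}.

\begin{propo}
Consider the Poisson model with $k=2$, uniform $w$ and $\psi=(1+\theta xy)/2$. Fix
$c>1$ and let $d=c/\theta$. For all small $\theta>0$, the fixed point $\unif$ is
extremal, but reconstruction is solvable for $\{G_N\}$.
\end{propo}
\begin{proof}
The proof of extremality for Theorem~\ref{thm:ising} does not depend on the signs of
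the couplings, and $d\theta^2=c\theta<1$. By symmetry $\pi_N=\unif$. If reconstruction
were unsolvable, Proposition~\ref{prop:nec} would give
$\limsup F_N\le\cB(\unif)=-\gamma\log2$. On the other hand, the variational principle
with independent spins of mean $a$ gives
\[
\liminf F_N\ge-\gamma\log2+\gamma\Big[\tfrac12\log(1-\theta^2)
+a^2\operatorname{artanh}\theta\Big]-\frac{a^2}2-O(a^4).
\]
As $\theta\to0$ the middle term tends to $ca^2/2$. Choosing $a$ small and then
$\theta$ small gives a contradiction.
\end{proof}

For models that are not frustrated, Theorem~\ref{thm:general}(c) gives a necessary
condition for unsolvability, and we do not have a criterion on the tree that is both
necessary and sufficient. For general hard constraints, our proof lacks both the
lower bound on messages used in Section~\ref{sec:endo} and a way to repair $o(N)$
violated constraints. In particular, the equivalence for zero-temperature $k$-SAT
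with small $k$ is not settled here.

\end{document}
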